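# Generic rigidity in dimension four is equivalent to Edmonds' problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the complexity of generic rigidity in every fixed dimension $d\ge4$. Deciding whether a graph is generically rigid in $\mathbb R^d$ is polynomial-time equivalent to deciding whether an arbitrary symbolic determinant is nonzero. The same holds for generic global rigidity, and for generic matrix completion in every fixed rank $r\ge3$. A Laman-type good characterization in any of these cases would therefore imply new circuit lower bounds. We also determine exactly when bipartite rigidity depends on the characteristic, which disproves a conjecture of Brakensiek, Dhar, Gao, Gopi and Larson. The proofs encode the variables of the determinant as cross-ratios.

## 1. Introduction

### 1.1 The problems

Place the vertices of a graph $G=(V,E)$, with $|V|\ge d+2$, at *generic* points of $\mathbb R^d$: their coordinates are algebraically independent over $\mathbb Q$. We identify vertices with their positions and call edges *bars*. Given velocities $\dot x\in\mathbb R^d$, the *strain* of a pair of vertices is
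$$e(x,y)=(x-y)\cdot(\dot x-\dot y).$$
A *motion* is a choice of velocities with zero strain on every bar. It is *trivial* if $\dot x=T(x)$ for an affine map $T$ with skew-symmetric linear part.

Let $\operatorname{dof}(G)$ be the dimension of the space of motions modulo trivial ones. The graph is *rigid* if $\operatorname{dof}(G)=0$; this agrees with rigidity under continuous deformations [1]. It is *independent* if the bar equations are linearly independent. It is *globally rigid* if the bar lengths determine the placement up to congruence.

There is a bipartite analogue [17]. Fix integers $r,s$ and a prime field $\mathbb F$. Let $G$ have parts $A,B$ with $|A|\ge r$ and $|B|\ge s$. Choose vectors $p_a\in K^r$ for $a\in A$ and $p_b\in K^s$ for $b\in B$, with coordinates algebraically independent over $\mathbb F\subset K$. Velocities are now functionals $f_a\in(K^s)^*$ and $f_b\in(K^r)^*$, and
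$$e(a,b)=e(b,a)=f_a(p_b)+f_b(p_a).$$
The trivial motions are $f_a=\Phi(p_a,\cdot)$, $f_b=-\Phi(\cdot,p_b)$, where $\Phi$ is bilinear. Define dof, *$(r,s)$-rigidity* and *$(r,s)$-independence* as before.

In characteristic zero, $(r,r)$-rigidity says that the entries indexed by $G$ determine a generic rank-$r$ matrix up to finitely many choices [22]. Also, $(r,r)$-independence is independence in Kalai's hyperconnectivity matroid $\mathcal H_r$, restricted to bipartite graphs. In any characteristic, the $(r,s)$-independent graphs are the correctable erasure patterns of maximally recoverable tensor codes with $r$ and $s$ parity checks. See [6] for these two identifications.

It is a long-standing problem to find deterministic polynomial-time tests for these properties, or at least *good characterizations*, meaning membership in $\mathrm{NP}\cap\mathrm{coNP}$. See the survey [10].

### 1.2 Previous results

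For $d\le2$, rigidity and global rigidity have good characterizations and polynomial-time tests. In the plane this is due to Pollaczek-Geiringer and Laman [18], Lovász and Yemini [19], Connelly [9], and Jackson and Jordán [14]. For every $d$ there are randomized polynomial-time tests [1, 12].

For $d=3$ a good characterization is conjectured. Clinch, Jackson and Tanigawa [8] proved it for a cofactor matroid that is conjecturally the rigidity matroid; see [13] for recent progress.

Jackson and Tanigawa [15] conjectured rank formulas that would give good characterizations for all $d$ and all $(r,s)$. Bulavka and Tancer [7] refuted the rigidity formula for $d\ge5$.

Bipartite rigidity is in P when $\min(r,s)=1$; see [6]. For $(2,2)$, Bernstein [2] characterized independence by orientations. Brakensiek, Chen, Dhar and Zhang [5] gave a deterministic polynomial-time algorithm for all $(r,s)$, conditional on a conjecture of Mason. Tyomkyn [24] refuted that conjecture, and the bipartite formula of [15], for all $r,s\ge2$.

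These counterexamples exclude particular formulas but leave the complexity open. Hardness theorems such as Saxe's [21] concern specially chosen lengths or coordinates. To our knowledge, no hardness result was known for the generic problems above, where the input is only a graph.

### 1.3 New results

A *pencil* is a square matrix $M=M_0+z_1M_1+\dots+z_qM_q$, where the $M_k$ are integer matrices written in binary. Let $\nu_{\mathbb F}(M)$ be its nullity over $\mathbb F(z_1,\dots,z_q)$. *Edmonds' problem* [11], or symbolic determinant identity testing, asks whether $\nu_{\mathbb Q}(M)=0$.

**Theorem 1.** Fix $d\ge4$. From a pencil $M$ one can construct, in deterministic polynomial time, a simple graph $G$ with $d|V|-\binom{d+1}2$ edges such that $\operatorname{dof}(G)=\nu_{\mathbb Q}(M)$ in $\mathbb R^d$.

**Theorem 2.** Fix $r,s\ge2$ with $(r,s)\ne(2,2)$. From a pencil $M$ one can construct, in deterministic polynomial time, a simple bipartite graph $G$ with $s|A|+r|B|-rs$ edges such that $\operatorname{dof}(G)=\nu_{\mathbb F}(M)$ over every prime field $\mathbb F$.

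**Corollary 3.** Each of the following is equivalent to Edmonds' problem under deterministic polynomial-time many-one reductions:

1. rigidity, independence, and global rigidity in $\mathbb R^d$, for any fixed $d\ge4$;
2. $(r,s)$-rigidity and $(r,s)$-independence in characteristic zero, for any fixed $r,s\ge2$ other than $(2,2)$;
3. finite completability of generic rank-$r$ matrices, and independence in $\mathcal H_r$, for any fixed $r\ge3$.

If any of these problems has a good characterization, then $\mathrm{NEXP}\not\subset\mathrm{P/poly}$ or the permanent has no polynomial-size arithmetic formulas over $\mathbb Z$.

This does not rule out a deterministic polynomial-time algorithm. It shows that one exists for rigidity in $\mathbb R^4$ exactly when one exists for all symbolic determinants, and likewise for good characterizations.

**Corollary 4.** Let $r,s\ge1$. The class of $(r,s)$-independent graphs is the same in all characteristics if and only if $\min(r,s)=1$ or $r=s=2$. In every other case, for each prime $p$ some graph is dependent in characteristic $p$ and independent in all other characteristics.

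The "if" part is due to Brakensiek, Dhar, Gao, Gopi and Larson [6]. They conjectured an extension of Bernstein's theorem to all ranks, and showed that it would imply characteristic independence for all $(r,s)$. That conjecture is therefore false.

The complexity for $d=3$ and for $(r,s)=(2,2)$ is not settled here.

### 1.4 The idea

Betti, Borovik, Finkel, Sturmfels and Zacovic [3] treat a rigidity-type matrix, the scattering matrix of a graph, as a family of linear systems over the moduli space $\mathcal M_{0,n}$. Its matroid is $\mathcal H_2$. Momentum conservation cancels every scale factor attached to a vertex, and only generalized cross-ratios remain.

A similar cancellation occurs in our construction. First we write an arbitrary pencil as a linear system on a graph, whose parameters are the cross-ratios of $m$ points on $\mathbb P^1$. Then we realize this system by a generic framework. We cannot choose coordinates, so every gadget introduces an uncontrolled coefficient. We arrange that these coefficients enter only as scale factors attached to the vertices of an incidence graph. They cancel, leaving the prescribed system over $\mathcal M_{0,m}$.

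Cancellation of generic coefficients around a cycle also occurs in Tyomkyn's circuits [24]. Our arithmetic follows von Staudt's constructions. Our Euclidean gadgets use the connection between bipartite frameworks and quadrics found by Bolker and Roth [4] and Whiteley [27].

## 2. A universal linear system over $\mathcal M_{0,m}$

A *network* is a loopless multigraph on a set $U$ of *nodes* and a root $*$. It has exactly $2|U|$ edges, each with a label in $\{1,\dots,m\}$, where $m\ge3$. Edges between two nodes are called *links*. We require that each node meets

- at most one root edge,
- two or three links, and
- at most three distinct labels.

Given $v_1,\dots,v_m\in K^2$, a *solution* assigns a functional $g_u\in(K^2)^*$ to each node, with $g_*=0$, so that
$$g_u(v_i)=g_w(v_i)\qquad\text{for each edge }uw\text{ with label }i.\tag{1}$$
This is a parallel drawing problem in which directions may repeat. Let $\nu_{\mathbb F}(N)$ be the dimension of the solution space of a network $N$ when the coordinates of the $v_i$ are algebraically independent over $\mathbb F$.

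The dimension is unchanged by $\mathrm{GL}_2$ and by rescaling each $v_i$. We may therefore compute it at
$$v_1=(1,0),\quad v_2=(0,1),\quad v_3=(1,1),\quad v_{3+k}=(1,z_k),\tag{2}$$
where the cross-ratios $z_1,\dots,z_{m-3}$ are algebraically independent.

**Lemma 5.** From a pencil $M$ one can construct in polynomial time a network $N$, with $m=q+3$, such that $\nu_{\mathbb F}(N)=\nu_{\mathbb F}(M)$ for every $\mathbb F$.

*Proof.* Start with the square system $MY=0$ in unknowns $Y_1,\dots,Y_n$. In each equation, move the negative terms to the other side and add $Y_1+\dots+Y_n$ to both sides. Each side is now a nonempty sum of terms $cY_j$ and $cz_kY_j$ with positive integers $c$.

Evaluate each side one operation at a time, introducing a new unknown and its defining equation for each operation. Multiplication by $c$ takes $O(\log c)$ additions. We obtain a square system of polynomial size and the same nullity, with equations of the forms
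$$Y=Y',\qquad Y=z_kY',\qquad Y=Y'+Y''.\tag{3}$$
Every unknown occurs at least twice, counting multiplicity.

Replace each unknown that occurs $j$ times by $j$ copies, one for each occurrence. Join the copies in a path of $j-1$ equations $Y=Y'$. The system remains square and keeps its nullity. Each unknown now occurs in one old equation and in one or two new equations.

Use the normalization (2) and write $g_u=(\xi_u,\eta_u)$. Edges with labels $1,2,3,3+k$ equate, respectively, the values of $\xi$, $\eta$, $\xi+\eta$, $\xi+z_k\eta$ at their ends.

For each unknown $Y$, create a node $Y$ with a root edge labelled $2$. Thus $g_Y=(\xi_Y,0)$. Encode the equations (3) as follows.

- For $Y=Y'$, add a link $YY'$ labelled $1$.
- For $Y=z_kY'$, add a node $h$ and edges $h*,\ hY',\ hY$ labelled $1,3,3+k$. They say that $g_h=(0,\xi_{Y'})$ and $\xi_Y=z_k\xi_{Y'}$.
- For $Y=Y'+Y''$, add nodes $h,h'$ and edges $h'*,\ h'Y'',\ hh',\ hY',\ hY$ labelled $1,3,2,1,3$. They say that $g_{h'}=(0,\xi_{Y''})$, $g_h=(\xi_{Y'},\xi_{Y''})$ and $\xi_Y=\xi_{Y'}+\xi_{Y''}$.

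The solution spaces are isomorphic, and every node satisfies the three local conditions. Each unknown contributes $-1$ to $\#\text{edges}-2\,\#\text{nodes}$, and each equation contributes $+1$. The total is zero because the system is square. ∎

## 3. Couplers

This section applies to both the Euclidean and the bipartite setting. Let $n_x$ be the dimension of the velocity space of a vertex $x$.

**Definition.** A *$k$-coupler on $(x,x';y_1,\dots,y_k)$* is a graph with these $k+2$ distinct vertices as *terminals*, and with no bar between two terminals. Its other vertices are *internal*. It must satisfy two conditions.

**(C1)** For every generic placement there is a scalar $\gamma\ne0$ such that restriction to the terminals is a bijection from the motions onto the terminal velocities satisfying
$$e(x,y_i)=\gamma\,e(x',y_i)\qquad(i=1,\dots,k).\tag{4}$$

**(C2)** The number of bars is $k+\sum_{w\text{ internal}}n_w$.

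We call $\gamma$ the *ratio*. We cannot control its value, but it is the same in all $k$ equations.

We always attach a coupler to a graph using new internal vertices. By (C1), it may then be replaced by the equations (4) when computing motions. By (C2), it changes the *excess* $|E|-\sum_w n_w$ exactly as $k$ bars would.

**Lemma 6.** Suppose that (C2) holds, that every motion satisfies (4), and that the only motion with all terminals at rest is zero. Then (C1) holds.

*Proof.* The $i$-th equation of (4) involves the velocity of $y_i$ and of no other $y_j$. The coefficient of that velocity is $(y_i-x)-\gamma(y_i-x')$ in the Euclidean case, and $p_x-\gamma p_{x'}$ in the bipartite case. It is nonzero by genericity, since all dimensions we use are at least two.

So the solutions of (4) form a space of dimension $\sum_{w\text{ terminal}}n_w-k$. By (C2), the space of motions has at least this dimension. It injects into the solution space, so the restriction map is bijective. ∎

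## 4. Couplers in $\mathbb R^4$

For a polynomial $Q(x)=x\cdot Hx+2h\cdot x+\kappa$ with $H$ symmetric, put $W(x)=Hx+h$. Then
$$(x-y)\cdot\bigl(W(x)+W(y)\bigr)=Q(x)-Q(y).\tag{5}$$
Part (a) of the next lemma is a special case of [4, 27]. We include a proof.

**Lemma 7.** Consider a generic complete bipartite framework in $\mathbb R^4$ with parts $S=\{x,x'\}\cup C$ and $Z$, where $|C|=4$ and $|Z|=5$.

(a) For every motion there are a trivial motion $T$ and a polynomial $Q$ of degree at most two, vanishing on $S\cup Z$, such that the velocities are $T+W$ on $S$ and $T-W$ on $Z$.

(b) Let $y$ be a further generic vertex joined to all of $C$. Let $\varphi$ be a nonzero affine function vanishing on $C$. Every extension of the motion to $y$ satisfies
$$e(\sigma,y)=-Q(y)\,\frac{\varphi(\sigma)}{\varphi(y)}\qquad(\sigma\in S).\tag{6}$$
If $Q(y)=0$, then $\dot y=T(y)-W(y)$.

*Proof.* (a) Choose a five-element set $S_0\subset S$. Both $S_0$ and $Z$ are affine bases. Let $F$ and $F'$ be the affine maps interpolating the velocities on $S_0$ and $Z$. Let $\mu$ and $\mu'$ be the affine functions interpolating $\sigma\cdot F(\sigma)$ on $S_0$ and $\zeta\cdot F'(\zeta)$ on $Z$. The function
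$$\mu(\sigma)+\mu'(\zeta)-\zeta\cdot F(\sigma)-\sigma\cdot F'(\zeta)$$
is affine in each argument. On $S_0\times Z$ it equals $e(\sigma,\zeta)=0$, so it vanishes identically.

Its bilinear part shows that the linear part of $F'$ is minus the transpose of that of $F$. Hence $T=(F+F')/2$ is trivial, and $W=(F-F')/2$ has symmetric linear part. Let $Q$ correspond to $W$. By (5), $Q(\sigma)=Q(\zeta)$ on $S_0\times Z$. Choose its constant term so that $Q$ vanishes on $S_0\cup Z$.

Write the velocity of the sixth point $\sigma\in S$ as $T(\sigma)+W(\sigma)+w$. Its bars give $Q(\sigma)+(\sigma-\zeta)\cdot w=0$ for all $\zeta\in Z$. Since $Z$ is an affine basis, $w=0$ and $Q(\sigma)=0$.

(b) Write $\dot y=T(y)-W(y)+w$. By (5),
$$e(\sigma,y)=-Q(y)-(\sigma-y)\cdot w\qquad(\sigma\in S).$$
The right side is an affine function of $\sigma\in\mathbb R^4$. It vanishes on $C$, so it is a multiple of $\varphi$. Its value at $y$ is $-Q(y)$, which gives (6). If $Q(y)=0$, this function is zero and so $w=0$. ∎

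Polynomials of degree at most two on $\mathbb R^4$ form a space of dimension $15$. Vanishing on a line imposes three independent conditions. Vanishing on two skew lines imposes six: in suitable homogeneous coordinates, six distinct coefficients must vanish. Each further generic point lowers the dimension by one until it reaches zero, because a nonzero polynomial defined over the field of the earlier points cannot vanish there.

Consequently:

> $(\ast)$ For generic data, no nonzero such polynomial vanishes on two lines and nine further points, or on one line and twelve further points.

**Lemma 8.** There is a $2$-coupler in $\mathbb R^4$.

*Proof.* Take the framework of Lemma 7 and join each of $y_1,y_2$ to all of $C$. There are nine internal vertices and $30+8=4\cdot9+2$ bars, so (C2) holds. By (6), every motion satisfies (4) with $\gamma=\varphi(x)/\varphi(x')\ne0$.

Suppose the terminals are at rest. All strains between terminals then vanish. By Lemma 7(b), $Q(y_i)=0$ and $\dot y_i=T(y_i)-W(y_i)$. Therefore
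$$0=e(x,x')=(x-x')\cdot H(x-x'),$$
$$0=e(y_1,y_2)=-(y_1-y_2)\cdot H(y_1-y_2).$$
On each of the lines $xx'$ and $y_1y_2$, the polynomial $Q$ thus has degree at most one and has two zeros. So it vanishes on both lines. It also vanishes at the nine internal vertices, and $(\ast)$ gives $Q=0$.

The motion is therefore $T$, which vanishes at four affinely independent points. Its linear part is skew-symmetric of rank at most one, hence zero. So $T=0$, and Lemma 6 applies. ∎

**Lemma 9.** There is a $3$-coupler in $\mathbb R^4$.

*Proof.* Take the framework of Lemma 7. For $i=1,2,3$, add an internal vertex $t_i$ joined to all of $C$ and to $y_i$. Attach a $2$-coupler on $(y_i,t_i;x,x')$, with ratio $\beta_i$.

Outside these three couplers there are twelve internal vertices and $30+12+3=45$ bars. The couplers count as six more bars. Since $51=4\cdot12+3$, condition (C2) holds.

With $\gamma=\varphi(x)/\varphi(x')$, every motion satisfies
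$$e(x,y_i)=\beta_i\,e(x,t_i)=\beta_i\gamma\,e(x',t_i)=\gamma\,e(x',y_i).$$

Suppose the terminals are at rest. Then $e(x,t_i)=0$, so $Q(t_i)=0$ by (6). As in Lemma 8, $Q$ vanishes on the line $xx'$. It also vanishes at the twelve points of $C\cup Z\cup\{t_1,t_2,t_3\}$, so $Q=0$ by $(\ast)$. These twelve points therefore move by a trivial motion $T$ with
$$T(x)=T(x')=0,\qquad (t_i-y_i)\cdot T(t_i)=0\quad(i=1,2,3).$$

These linear conditions force $T=0$. Full rank is a Zariski open condition, so it suffices to check one placement. Take $x=0$, $x'=\mathbf e_4$, $t_i=\mathbf e_i$ and $(y_1,y_2,y_3)=(\mathbf e_2,\mathbf e_3,\mathbf e_1)$. Then $T$ is a skew-symmetric matrix with zero fourth column and $T_{21}=T_{32}=T_{13}=0$, so $T=0$.

All terminals of the three $2$-couplers are now at rest, and hence so are their internal vertices. Lemma 6 applies. ∎

## 5. Proof of Theorem 1

First let $d=4$. Let $N$ be the network of Lemma 5.

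### The graph

**Ground.** Take vertices $b_1,\dots,b_m,c_1,c_2,c_3,o,o'$. Put a rigid graph $\Gamma$ on them by starting with $K_5$ and adding vertices of degree four. It has excess $-10$.

**Nodes.** For each node $u$, choose a set $L_u$ of exactly three labels that contains all labels at $u$. Add vertices $a_u,a'_u$ and the bars $a'_ub_i$ for $i\in L_u$. Attach a $3$-coupler on $(a_u,a'_u;c_1,c_2,c_3)$, with ratio $\delta_u$.

**Root edges.** For a root edge at $u$ with label $i$, add the bar $a_ub_i$.

**Links.** For a link $\varepsilon=uw$ with label $i$, add a vertex $t_\varepsilon$ and the bar $t_\varepsilon o'$. Attach a $2$-coupler on $(b_i,t_\varepsilon;a_u,a_w)$, with ratio $\beta_\varepsilon$.

**Hub.** For each node $u$ with links $\varepsilon_1,\dots,\varepsilon_k$, where $k\in\{2,3\}$, attach a $k$-coupler on $(a_u,o;t_{\varepsilon_1},\dots,t_{\varepsilon_k})$, with ratio $\gamma_u$.

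The resulting graph $G$ is simple and has size $O(|U|+m)$.

Each node changes the excess by $3+3-8=-2$. Each root edge changes it by $+1$. Each link, together with its two hub equations, changes it by $1+2+2-4=+1$. Since $N$ has $2|U|$ edges, $G$ has $4|V|-10$ bars.

### Its motions

Every motion of $G$ is uniquely the sum of a trivial motion and a motion with $\Gamma$ at rest. So $\operatorname{dof}(G)$ is the dimension of the space of motions with $\Gamma$ at rest. We compute this space.

For a vertex $a$, put $f_a(x)=(a-x)\cdot\dot a$. The map $\dot a\mapsto f_a$ is an isomorphism onto the affine functions vanishing at $a$. For every ground vertex $x$ we have $e(a,x)=f_a(x)$.

Let $\mathcal L$ be the two-dimensional space of affine functions vanishing at $c_1,c_2,c_3$.

*Step 1: nodes.* Let $\psi_u$ be a nonzero affine function vanishing at $a'_u$ and at the three points $b_i$, $i\in L_u$. The three bars at $a'_u$ say that $f_{a'_u}=\lambda_u\psi_u$ for some scalar $\lambda_u$. The $3$-coupler says that $f_{a_u}-\delta_uf_{a'_u}\in\mathcal L$. Since $\gamma_u\ne0$, we can write this as
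$$f_{a_u}=\delta_u\lambda_u\psi_u+\gamma_ug_u,\qquad g_u\in\mathcal L.$$

The remaining requirement is $f_{a_u}(a_u)=0$. Since $\delta_u\psi_u(a_u)\ne0$, it determines $\lambda_u$ uniquely and linearly from $g_u$. Thus the velocities of $a_u,a'_u$ allowed by these constraints correspond bijectively to $g_u\in\mathcal L$. They satisfy
$$e(a_u,b_i)=\gamma_u\,g_u(b_i)\qquad(i\in L_u).\tag{7}$$
In particular, the bar for a root edge with label $i$ says that $g_u(b_i)=0$.

*Step 2: links.* Let $\varepsilon=uw$ have label $i$, and write $t=t_\varepsilon$. The five points $t,a_u,a_w,o,o'$ are affinely independent. For fixed $\dot a_u$ and $\dot a_w$, the map
$$\dot t\longmapsto\bigl(e(a_u,t),\ e(a_w,t),\ e(o,t),\ e(o',t)\bigr)$$
is therefore an affine bijection of $\mathbb R^4$. Put $\tau=e(o,t)$. Exactly five equations involve $\dot t$. The bar and the two hub equations are
$$e(o',t)=0,\qquad e(a_u,t)=\gamma_u\tau,\qquad e(a_w,t)=\gamma_w\tau.$$
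They have exactly one solution $\dot t$ for each value of $\tau$. By (7), the two equations of the link's coupler become
$$\gamma_u\,g_u(b_i)=\beta_\varepsilon\gamma_u\,\tau,\qquad \gamma_w\,g_w(b_i)=\beta_\varepsilon\gamma_w\,\tau.\tag{8}$$
The factors $\gamma_u,\gamma_w$ cancel. Hence a velocity $\dot t$ exists if and only if $g_u(b_i)=g_w(b_i)$, and it is then unique.

*Step 3: identification.* The motions with $\Gamma$ at rest thus correspond linearly and bijectively to the solutions of (1), where $v_i\in\mathcal L^*$ is evaluation at $b_i$.

Choose a basis $\ell_1,\ell_2$ of $\mathcal L$ defined over the field generated by the coordinates of $c_1,c_2,c_3$. The linear parts of $\ell_1,\ell_2$ are independent, because $\mathcal L$ contains no nonzero constant. Hence the coordinates of the vectors $v_i=(\ell_1(b_i),\ell_2(b_i))$ are algebraically independent. We conclude that
$$\operatorname{dof}(G)=\nu_{\mathbb Q}(N)=\nu_{\mathbb Q}(M).$$

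### Higher dimensions

The *cone* over $G$ is obtained by adding a vertex joined to all others. By Whiteley's coning theorem [26], the generic rank of the bar equations of the cone in $\mathbb R^{d+1}$ is $|V|$ plus the generic rank for $G$ in $\mathbb R^d$. The quantity $d|V|-\binom{d+1}2$ also grows by $|V|$. So coning preserves both dof and the required edge count. Cone $d-4$ times. ∎

## 6. Proof of Theorem 2

All arguments in this section hold in every characteristic. First let $(r,s)=(3,2)$. Then $n_a=2$ for $a\in A$ and $n_b=3$ for $b\in B$.

A complete bipartite graph with at least three $A$-vertices and two $B$-vertices is rigid. Indeed, subtract a trivial motion to put three $A$-vertices at rest. Each $f_b$ then vanishes on a basis, and hence so does each $f_a$. Call such a graph a *body*.

We need the following analogue of Lemma 7(b). Let $\{x,x'\}\cup C$ lie on one side of a body, where $|C|=2$ for side $A$ and $|C|=1$ for side $B$. Let $y$ be a vertex on the other side, joined to all of $C$. Let $\varphi$ be a nonzero functional vanishing on the vectors $p_c$, $c\in C$.

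Subtract the body's trivial motion $\Phi$ from all velocities. This changes no strain, and the bars from $y$ to $C$ now say that $f_y$ is a multiple of $\varphi$. Hence
$$e(x,y)=\frac{\varphi(p_x)}{\varphi(p_{x'})}\,e(x',y).\tag{9}$$
Moreover, $e(x,y)=0$ only if $y$ moves by $\Phi$.

**A $2$-coupler with $x,x'\in B$.** Take a body with three internal $A$-vertices and with $B$-side $\{x,x',c\}$. Add the bars $cy_1$ and $cy_2$. There are $11$ bars and $9$ internal velocity coordinates, so (C2) holds. Equation (9) gives (4).

If the terminals are at rest, then $\Phi(\cdot,p_x)=\Phi(\cdot,p_{x'})=0$. Since $p_x,p_{x'}$ span $K^2$, we get $\Phi=0$. Lemma 6 applies.

**A $k$-coupler with $x,x'\in A$, for $k\ge2$.** Take a body with $A$-side $\{x,x',c_1,c_2\}$ and two internal $B$-vertices. Add the bars $c_1y_1$ and $c_1y_2$. For each $i$, add an internal vertex $t_i\in B$ joined to $c_1,c_2$, and attach the preceding $2$-coupler on $(y_i,t_i;x,x')$.

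Counting each $2$-coupler as two bars, there are $10+4k$ bars and $10+3k$ internal velocity coordinates. So (C2) holds. Equation (9) at $t_i$, combined with the $i$-th $2$-coupler, gives (4) exactly as in Lemma 9.

Suppose the terminals are at rest. Then $e(x,t_i)=0$, so each $t_i$ moves by $\Phi$. We have $\Phi(p_x,\cdot)=\Phi(p_{x'},\cdot)=0$, and the bars $c_1y_1,c_1y_2$ give $\Phi(p_{c_1},\cdot)=0$. These three vectors span $K^3$, so $\Phi=0$. The $2$-couplers are then at rest too, and Lemma 6 applies.

**The graph.** Let the ground be $K_{3,m}$, with $B$-side $b_1,\dots,b_m$. Let $o$ be one of its $A$-vertices. The ground is rigid and has excess $-6$. Given the network $N$, add:

- a vertex $a_u\in A$ for each node $u$;
- the bar $a_ub_i$ for each root edge at $u$ with label $i$;
- a vertex $t_\varepsilon\in B$ and a $2$-coupler on $(b_i,t_\varepsilon;a_u,a_w)$, with ratio $\beta_\varepsilon$, for each link $\varepsilon=uw$ with label $i$;
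- a coupler on $(a_u,o;t_{\varepsilon_1},\dots,t_{\varepsilon_k})$, with ratio $\gamma_u$, for each node $u$ with links $\varepsilon_1,\dots,\varepsilon_k$.

Nodes change the excess by $-2$, root edges by $+1$, and links by $2+2-3=+1$. So $G$ has $2|A|+3|B|-6$ bars.

Put the ground at rest. Set $v_i=p_{b_i}$ and $g_u=f_{a_u}/\gamma_u$. Then $e(a_u,b_i)=\gamma_ug_u(v_i)$, and each root bar says that $g_u(v_i)=0$.

For a link $\varepsilon=uw$, the vectors $p_{a_u},p_{a_w},p_o$ form a basis of $K^3$. So the velocity of $t_\varepsilon$ corresponds bijectively to its three strains against $a_u,a_w,o$. The two hub equations leave $\tau=e(o,t_\varepsilon)$ free. As in (8), the link's coupler then says that
$$g_u(v_i)=\beta_\varepsilon\tau=g_w(v_i).$$
Thus the motions with the ground at rest correspond linearly and bijectively to the solutions of (1). Hence $\operatorname{dof}(G)=\nu_{\mathbb F}(M)$.

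**Other parameters.** We use bipartite coning [17]. Add a vertex $a^*\in A$ joined to all of $B$, and replace $r$ by $r+1$. Modulo trivial motions we may assume $f_{a^*}=0$. The new bars then say that each $f_b$ is a functional on $K^{r+1}/\langle p_{a^*}\rangle\cong K^r$.

The images of the other $p_a$ in this quotient are generic. The trivial motions with $f_{a^*}=0$ are exactly the trivial motions of the quotient system. So dof is unchanged. Both $|E|$ and $s|A|+r|B|-rs$ grow by $|B|$.

By coning on either side and exchanging sides, we reach every required pair from $(3,2)$. ∎

## 7. Proofs of the corollaries

### Corollary 3: hardness

The graphs in Theorems 1 and 2 have exactly the number of edges of a minimally rigid graph. For them, rigidity and independence are both equivalent to $\det M\ne0$. Together with the identifications in §1.1, this proves every hardness statement except that for global rigidity.

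For that case we use a lemma of Tanigawa [23, Lemma 4.1]:

> Let $w$ be a vertex of degree greater than $d$ in a graph $J$. Suppose that $J-w$ is rigid in $\mathbb R^d$, and that $J-w$ with all neighbours of $w$ made pairwise adjacent is globally rigid in $\mathbb R^d$. Then $J$ is globally rigid in $\mathbb R^d$.

Apply Theorem 1 to $M\oplus M$. This gives a graph $G$ on $V=\{x_1,\dots,x_n\}$. It is rigid if $\det M\ne0$, and has at least two degrees of freedom otherwise.

Form $G^+$ by adding a path $w_1\cdots w_n$ of new vertices. Join $w_j$ to $x_j,\dots,x_{j+d-2}$, with indices modulo $n$. Join each of $w_1,w_n$ to one more vertex of $V$.

We have added $n$ vertices and $dn+1$ bars. If $\det M=0$, then $\operatorname{dof}(G^+)\ge1$, so $G^+$ is not globally rigid.

Suppose $G$ is rigid. Put $G_n=G^+$. Obtain $G_{j-1}$ from $G_j$ by deleting $w_j$ and making its neighbours pairwise adjacent. The graph $G_j-w_j$ is rigid, since it contains $G$ with $w_1,\dots,w_{j-1}$ added successively with $d$ bars each.

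In $G_j$, the vertex $w_j$ is adjacent to every vertex of $V$ that was adjacent in $G^+$ to one of $w_j,\dots,w_n$. There are at least $d$ of these. If $j\ge2$, it is also adjacent to $w_{j-1}$. If $j=1$, it is adjacent to all of $V$. So its degree always exceeds $d$, and $G_0$ is complete. By Tanigawa's lemma and induction, $G^+$ is globally rigid.

### Corollary 3: reductions to Edmonds' problem

Determinants have polynomial-size algebraic branching programs [20], and such programs convert into determinants of pencils [25]. Both constructions take polynomial time. Programs can be added, multiplied, and substituted for the edge labels of other programs. So the nonvanishing of any bounded-depth composition of polynomial-size sums, products and determinants reduces to Edmonds' problem.

Let $R$ be the matrix of the bar equations, with indeterminate coordinates and one row per bar. Rigidity and independence each have the form $\operatorname{rank}R\ge\rho$. This is equivalent to $\det(PRP')\ne0$, where $P,P'$ are matrices of new indeterminates and $PRP'$ is $\rho\times\rho$. The same argument applies to the bipartite and hyperconnectivity matrices.

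For global rigidity, let $n=|V|$ and $\rho=dn-\binom{d+1}2$. A *stress* is a vector $\omega\in\ker R^{\mathsf T}$. Its stress matrix $\Omega(\omega)$ is the Laplacian with edge weights $\omega$, and has rank at most $n-d-1$. By [9, 12], $G$ is globally rigid exactly when some stress attains this rank.

If $|E|\le\rho$, then $G$ is either flexible or has no nonzero stress, so the answer is no. Otherwise form an $|E|\times|E|$ matrix $D$. Its first $\rho$ rows are indeterminate linear combinations of the rows of $R^{\mathsf T}$, and its other entries are new indeterminates.

Then $\det D\ne0$ exactly when $G$ is rigid. In that case the last column $\omega$ of the adjugate of $D$ spans a generic line in the stress space. Hence $G$ is globally rigid exactly when
$$\det D\cdot\det\bigl(P\,\Omega(\omega)\,P'\bigr)\ne0,$$
where $P,P'$ are new indeterminate matrices and the second determinant has order $n-d-1$. This is a composition of the required kind.

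Finally, a good characterization of any problem in Corollary 3 would put the set of identically singular pencils in NP. Every arithmetic formula converts in polynomial time to the determinant of a pencil [25], so formula identity testing would be in NP. Kabanets and Impagliazzo [16] proved that even a nondeterministic subexponential-time algorithm for formula identity testing implies the stated alternative. ∎

### Corollary 4

The cases $\min(r,s)=1$ and $r=s=2$ are proved in [6]. In every other case, apply Theorem 2 to the $1\times1$ pencil $M=(p)$. Its nullity is one in characteristic $p$ and zero in every other characteristic. ∎

## 8. The two remaining cases

The construction stops at a specific point in each remaining case. In $\mathbb R^3$, the analogue of the graph in Lemma 8 has $26$ bars and $21$ internal velocity coordinates, so (C2) fails. For $(r,s)=(2,2)$, the vertex $t_\varepsilon$ has only two velocity coordinates, so its three strains cannot be prescribed independently. The complexity of rigidity in $\mathbb R^3$, and of independence in the scattering matroid $\mathcal H_2$, remains open.
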